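\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\nW}{[\![W]\!]}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}
\title{On the Instability of Rayleigh-Stable Taylor--Couette Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study viscous flow between coaxial no-slip cylinders of radii $1$ and $R$
and angular velocities $\Omega_1$ and $\Omega_2$, when the angular momentum
increases outwards. We prove that such a flow can be linearly unstable at all
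large Reynolds numbers, with growth rate at least $c\nu^{1/3}$. This happens
for every $R>1$ if the inner cylinder is at rest. For large $R$ it also happens
whenever $0\leq \Omega_1<3\Omega_2$ and $\Omega_1\neq\Omega_2$. In particular,
there are linearly unstable quasi-Keplerian flows, and there are unstable flows
arbitrarily close to rigid rotation.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the eigenproblem
\begin{equation}\label{eigen}
\begin{aligned}
(\lambda+in\Omega)u-2\Omega v+p'&=\nu\,(Lu-r^{-2}u-2inr^{-2}v),\\
(\lambda+in\Omega)v+2Au+inp/r&=\nu\,(Lv-r^{-2}v+2inr^{-2}u),\\
(\lambda+in\Omega)w+ikp&=\nu\,Lw,\\
(ru)'+inv+ikrw&=0
\end{aligned}
\end{equation}
on $1<r<R$, with $u=v=w=0$ at $r=1$ and $r=R$. Here $\nu>0$, $n\in\mathbb Z$,
$k\in\R$, $L=\partial_r^2+r^{-1}\partial_r-n^2r^{-2}-k^2$, and
$$
\Omega(r)=A+\frac{B}{r^2},\qquad
A=\frac{R^2\Omega_2-\Omega_1}{R^2-1},\qquad
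B=\frac{R^2(\Omega_1-\Omega_2)}{R^2-1}.
$$
These are the Navier--Stokes equations linearized at the Couette flow between
two rotating cylinders, for disturbances proportional to
$e^{\lambda t+in\theta+ikz}$.

Take $\Omega_2>0$. The flow is called \emph{Rayleigh-stable} if
$0\leq\Omega_1<R^2\Omega_2$, which says that $(r^2\Omega)^2$ increases with
$r$. Rayleigh \cite{R} showed that such flows are stable to inviscid
axisymmetric disturbances, and Synge \cite{Sy} proved that \eqref{eigen} with
$n=0$ has no growing mode for any $\nu$. The restriction to $n=0$ has long been
regarded as a technical one (see \cite{DR,GLS} for the subject). In other
words, the following has been widely assumed.

\begin{conjecture}\label{conj}
For a Rayleigh-stable flow, every eigenvalue of \eqref{eigen} has
$\Re\lambda\leq0$, whatever the values of $n$, $k$ and $\nu$.
\end{conjecture}

There are two regimes: the \emph{cyclonic} one, $\Omega_1<\Omega_2$, and the
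\emph{quasi-Keplerian} one, $\Omega_2<\Omega_1<R^2\Omega_2$. The second is the
laboratory model for accretion disks. Its linear stability is the premise of
the search for a subcritical transition there \cite{JBSG,GLS}. The closest
earlier work is that of Deguchi \cite{D}, who found growing modes in the
cyclonic regime by numerical computation. As far as we know, no instability has
been proved in either regime, and none has been reported in the quasi-Keplerian
regime. Rigorous instability results such as \cite{BGIY} concern flows that
violate Rayleigh's condition.

We show that Conjecture \ref{conj} is false in both regimes. Section
\ref{growing} states the result and reduces it to a criterion involving a
single inviscid mode. In Section \ref{green} we compute the effect of viscosity
by integrating along a rotated contour. Section \ref{wall} describes the
inviscid solution near the inner wall and completes the proof, and the last
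section lists what remains open.

It remains to say where the ideas come from. In his study of
$\mathcal{PT}$-symmetric oscillators, Shin \cite[\S2]{S} rotates the line of
integration, multiplies the equation by the conjugate solution and a phase, and
takes real parts. The phase is chosen so that the kinetic and potential terms
have the same sign. This is a form of Hille's Green's transform \cite[\S11.3]{H}.
Our basic estimate, Lemma \ref{transform}, is that argument with a phase that
varies along the contour. It lets us pass the critical layer without Airy
functions, and with constants that do not depend on the flow.

The rule that one should pass below the critical point goes back to Lin
\cite{L}, and complex deformation has been used for the Orr--Sommerfeld
equation by J\'ez\'equel and Wang \cite{JW}. The physical mechanism, in which a
viscous wall layer feeds a nearly neutral wave, is that of Tollmien and
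Schlichting. For plane flows it was made rigorous by Grenier, Guo and Nguyen
\cite{GGN}; see also \cite{LWZ}. Here the wave is an inertial wave that turns
with the inner cylinder.

\section{Rayleigh-stable flows have growing modes}\label{growing}

Our main theorem is the following.

\begin{theorem}\label{main}
There are positive functions $\mu_0(R)$, for $R>1$, and $R_0(\mu)$, for
$0<\mu<3$, with this property. Let $\Omega_2>0$ and $\Omega_1\neq\Omega_2$, and
suppose that either
\begin{enumerate}
\item[(i)] $R>1$ and $0\leq\Omega_1\leq\mu_0(R)\,\Omega_2$, or
\item[(ii)] $0\leq\Omega_1\leq\mu\,\Omega_2$ and $R\geq R_0(\mu)$, for some
$\mu<3$.
\end{enumerate}
Then the flow is Rayleigh-stable, and there are $c,\nu_0>0$ such that for every
$\nu\in(0,\nu_0)$ the problem \eqref{eigen} has an eigenvalue with
$$\Re\lambda\geq c\,\nu^{1/3},$$
for some $n=\pm1$ and some real $k=k(\nu)>0$.
\end{theorem}

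\begin{remark}
Case (i) includes the inner cylinder at rest, for every radius ratio. Case (ii)
includes the quasi-Keplerian flows with $\Omega_2<\Omega_1\leq\mu\Omega_2$. It
also shows that, in one fixed geometry, flows arbitrarily close to rigid
rotation are unstable at small viscosity. By the linearization principle
\cite{Y}, all these flows are nonlinearly unstable to disturbances of axial
period $2\pi/k$.
\end{remark}

From now on the flow is Rayleigh-stable and $B\neq0$, so $A>0$. We choose the
unit of time so that $|B|=\frac12$, and we take $n=-\operatorname{sgn}B$. Put
$$
\tau(r)=n(\Omega-\Omega_1)=\tfrac12(1-r^{-2}),\qquad
\lambda=-i(n\Omega_1+\omega),\qquad \sigma=\tau-\omega .
$$
Then $\lambda+in\Omega=i\sigma$ and $\Re\lambda=\Im\omega$. Write
$u=i\psi/r$, $Y=(\psi,p)^T$ and $U=(v,w)^T$. The last equation of \eqref{eigen}
reads $\psi'=-nv-krw$, and it expresses $u'$ and $u''$ through $\psi$, $U$ and
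$U'$. So \eqref{eigen} is equivalent to
\begin{equation}\label{system}
\begin{aligned}
Y'&=\sigma\sE Y+\sB U+\nu\,\ell_1(Y,U,U'),\\
i\sigma U-\nu U''&=i\sC Y+\nu\,\ell_2(Y,U,U'),
\end{aligned}
\end{equation}
with $\psi=0$ and $U=0$ at both ends. Here
$$
\sE=\begin{pmatrix}0&0\\ 1/r&0\end{pmatrix},\qquad
\sB=\begin{pmatrix}-n&-kr\\ 2\Omega&0\end{pmatrix},\qquad
\sC=-\begin{pmatrix}2A/r&n/r\\ 0&k\end{pmatrix}.
$$
The maps $\ell_1,\ell_2$ are linear, with coefficients that are polynomials in
$k$, $r$ and $1/r$ and do not involve $\nu$ or $\omega$. The solutions of
\eqref{system} form a six-dimensional space, and they are holomorphic in
$\Re r>0$.

When $\nu=0$ we have $U=\sC Y/\sigma$ and
\begin{equation}\label{inviscid}
Y'=\Bigl(\frac{\sM}{\sigma}+\sigma\sE\Bigr)Y,\qquad
\sM=\sB\sC=\frac1r\begin{pmatrix}2nA&N\\ -4A\Omega&-2n\Omega\end{pmatrix},
\qquad N=1+k^2r^2 .
\end{equation}
Note that $\operatorname{tr}\sM=r^{-3}=\tau'$ and $\det\sM=4A\Omega k^2$.
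Eliminating $p=(r\sigma\psi'-2nA\psi)/N$ gives the equation of Howard and Gupta
\cite{HG},
\begin{equation}\label{scalar}
\Bigl(\frac{r\psi'}{N}\Bigr)'+q_\omega\psi=0,\qquad
q_\omega=\frac{4Ak^2r}{N}\Bigl(\frac{\Omega}{\sigma^2}+\frac{n}{N\sigma}\Bigr)
-\frac1r .
\end{equation}

The point $\sigma=0$ is a regular singular point of \eqref{inviscid}. Its
exponents are the eigenvalues of $r^3\sM$ there. For $\omega=0$ it lies on the
inner wall, and the exponents $s$ and $1-s$ satisfy
$$s(1-s)=J(k):=4A\Omega_1k^2 .$$
Suppose $J(k)<\frac14$, and take $0\leq s<\frac12$. By the Frobenius method
\cite[Ch.~4]{CL}, there is a solution $Y^+=(\psi^+,p^+)^T=\tau^{1-s}P_+$, where
$P_+$ is analytic in $r\geq1$ and in $k$. Since $N\neq0$, the eigenvectors of
$\sM$ have nonzero first component. We normalize the first component of $P_+$
to be $1$ at $r=1$.

\begin{definition}
A number $k_0>0$ is a \emph{neutral wavenumber} if $J(k_0)<\frac14$ and
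$\psi^+(R,k_0)=0$.
\end{definition}

\begin{theorem}\label{criterion}
There is an absolute constant $J_*\in(0,\frac3{16}]$ such that the following
holds. If a Rayleigh-stable flow has a neutral wavenumber $k_0$ with
$J(k_0)\leq J_*$, then for all small $\nu$ the problem \eqref{eigen} has an
eigenvalue with $\Re\lambda\geq c\nu^{1/3}$, for a real $k$ that tends to $k_0$
as $\nu\to0$. Here $c>0$ does not depend on $\nu$.
\end{theorem}

This is proved in Section \ref{wall}. Neutral wavenumbers are supplied by the
next lemma.

\begin{lemma}\label{neutral}
{\rm (a)} If $J(k_*)<\frac14$ and $\psi^+(\cdot,k_*)$ has a zero in $(1,R]$,
then there is a neutral wavenumber $k_0\in(0,k_*]$.

{\rm (b)} At every neutral wavenumber, $\partial_k\psi^+(R,k_0)\neq0$.
\end{lemma}

\begin{proof}
(a) For $k=0$, equation \eqref{scalar} gives $\psi^+=\frac12(r-r^{-1})$. The
function $\tau^{s-1}\psi^+$ is continuous on $[1,R]\times[0,k_*]$ and equals $1$
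at $r=1$. So there is a least $k_0$ for which $\psi^+$ vanishes somewhere in
$(1,R]$, and $k_0>0$. A zero in $(1,R)$ would be simple and would persist for
smaller $k$. Hence the zero is at $R$.

(b) Let $(\psi,p)$ and $(\psi_*,p_*)$ be $Y^+$ at $k$ and at $k_0$. By
\eqref{inviscid},
$$
\Bigl(\frac{\psi p_*-\psi_*p}{\tau}\Bigr)'=(k^2-k_0^2)\,\frac{r\,p\,p_*}{\tau^2}.
$$
The quotient on the left tends to $0$ as $r\to1$, because both values of $s$
are less than $\frac12$. Integrate, divide by $k-k_0$ and let $k\to k_0$:
$$
\frac{p_*(R)}{\tau(R)}\,\partial_k\psi^+(R,k_0)
=2k_0\int_1^R\frac{r\,p_*^2}{\tau^2}\,dr .
$$
The integral is positive, since $\psi_*(R)=0$ forces $p_*(R)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem \ref{criterion} and Lemma \ref{neutral}, it is enough to find $k_*$
with $J(k_*)\leq J_*$ such that $\psi^+(\cdot,k_*)$ has a zero in $(1,R]$. On an
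interval $[r_1,r_2]$ the coefficient $r/N$ varies by a factor of at most
$r_2/r_1$. So by Sturm's comparison theorem, every real solution of
\eqref{scalar} with $\omega=0$ vanishes in $[r_1,r_2]\subset(1,R]$, provided
\begin{equation}\label{sturm}
\min_{[r_1,r_2]}\frac{Nq_0}{r}>\frac{r_2}{r_1}\,\frac{\pi^2}{(r_2-r_1)^2}.
\end{equation}

(i) Take $\mu_0<1$. Then $n=1$, $A=\Omega_1+\frac12$ and $\Omega=\Omega_1+\tau$,
with $0<\tau<\frac12$. Therefore $Nq_0/r\geq4k^2-k^2-1$. Thus \eqref{sturm}
holds on $[\frac12(1+R),R]$ for some $k_*$ that depends only on $R$. Since
$\Omega_2-\Omega_1=\tau(R)<\frac12$, we have $\Omega_1\leq\mu_0/(1-\mu_0)$. So
$J(k_*)\leq J_*$ if $\mu_0(R)$ is small.

(ii) For $R$ large, depending only on $\mu$, the flow is Rayleigh-stable and
$$
h:=\frac{|B|}{A}=\frac{|\Omega_1-\Omega_2|}{\Omega_2-R^{-2}\Omega_1}\leq h_0<2,
$$
where $h_0$ depends only on $\mu$. In particular $\Omega_1=A+B\leq3A$. Put
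$j=J_*/3$ and $k_*^2=jh^2$. Then $4A^2k_*^2=j$ and $J(k_*)\leq J_*$, and
$$
\frac{Nq_0}{r}=\frac{j}{\tau^2}\Bigl(\frac{\Omega}{A}+\frac{n\tau}{AN}\Bigr)
-jh^2-\frac1{r^2}.
$$
Here $\tau^{-2}>4$ and $\Omega/A\geq1-2r^{-2}$, while
$$\frac{\tau}{AN}\leq\frac{h}{1+jh^2r^2}\leq\frac1{2r\sqrt j}.$$
Hence $Nq_0/r\geq\frac12j(4-h_0^2)$ for $r\geq r_0(\mu)$. After enlarging
$r_0(\mu)$, we get \eqref{sturm} on $[r_0,2r_0]$. It remains to require
$R\geq2r_0$.
\end{proof}

\section{The Green's transform along a rotated contour}\label{green}

Fix a flow and a neutral wavenumber $k_0$ with $J(k_0)\leq\frac3{16}$. From here
on $s\in[0,\frac14]$ is the exponent at $k_0$, so $s>0$ exactly when
$\Omega_1>0$. We put
$$
\nu=\delta^2\e^3,\qquad \omega=\e e^{i\alpha},\qquad 0\leq\alpha\leq\frac\pi2,
\qquad k=k_0+O(\e^{1/2}),
$$
where $\delta\in(0,1)$ is fixed and $\e\to0$. We rescale by
$$r=1+\e x,\qquad X=(R-1)/\e,\qquad S=\sigma/\e,\qquad Y=\e Z,$$
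and we write $\Psi$ for the first component of $Z$.

When $\alpha$ is small, $S$ nearly vanishes at $x=1$. We therefore leave the
wall along a rotated ray.

\begin{definition}
Let $\Gamma$ be the polygonal path with vertices $0$, $2-\frac i2$, $4$ and $X$,
parametrized by $y=\Re x$, and let $\rho=1+y$. The \emph{near part} of $\Gamma$
is where $y\leq\e^{-1/2}$, and the rest is the \emph{far part}. We write
$\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(dy)$ and $L^1(dy)$. A
subscript $x$ denotes the complex derivative.
\end{definition}

In case (ii) of Theorem \ref{main}, $J$ is small only because $R$ is large. So
we must keep track of which constants depend on the flow. We use these
conventions.
\begin{itemize}
\item All estimates are asserted for small enough $\e$, uniformly in $\alpha$
and $k$. The symbols $O$ and $o$ refer to $\e\to0$ and may depend on the flow
and on $\delta$.
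\item The letter $C$ denotes constants independent of $\delta$ and $\e$. If
$\Omega_1>0$ they are absolute, and if $\Omega_1=0$ they may depend on the flow.
\item The letter $\Lambda$ denotes a function equal to $1$ on the near part and
to a constant of size $O(1)$ on the far part. We write $f\lesssim g$ for
$|f|\leq C\Lambda g$.
\end{itemize}
The factor $\Lambda$ is harmless, because
\begin{equation}\label{Lambda}
\Lambda\leq\rho,\qquad \|\Lambda/\rho\|\leq C .
\end{equation}

We also choose suitable Hermitian norms. Let $\sB_0,\sC_0,\sM_0$ be the values
at $r=1$, $k=k_0$. Suppose $\Omega_1>0$. On the space of the vectors $Z$, we
declare the two eigenvectors of $\sM_0$ with first component $1$ to be
orthonormal. On the space of the vectors $U$, we put $|U|=|\sB_0U|$, which is a
norm since $\det\sB_0=2\Omega_1k_0\neq0$. Then $\sB_0,\sC_0,\sM_0$ have norm at
most $1$, and $|\Psi|\leq\sqrt2\,|Z|$. If $\Omega_1=0$ we use the Euclidean
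norms. In both cases $\sB,\sC,\sM\lesssim1$, and their $x$-derivatives of order
$l=1,2$ are $O(\e^l)\lesssim\rho^{-l}$.

On $\Gamma$ we have $\Re r\geq1$ and $\Im r\leq0$, so $\Im\tau\leq0$. On the near
part $S=x(1+O(\e^{1/2}))-e^{i\alpha}$, and $\Gamma$ stays away from the arc
traced by $e^{i\alpha}$. On the far part $y/R^3\leq\tau/\e\leq y$. Hence
\begin{equation}\label{S}
\begin{gathered}
-\pi\leq\arg S\leq0,\qquad |\arg (dx/dy)|\leq\frac{\pi}{12},\qquad
|S_x|=|r|^{-3}\leq1,\\
C^{-1}\leq|S|\leq C\rho,\qquad 1/S\lesssim1/\rho .
\end{gathered}
\end{equation}

\begin{lemma}\label{transform}
Let $\delta\leq C^{-1}$. Let $W$, $G$ and $K$ be vector functions, holomorphic
near $\Gamma$, with
$$iSW-\delta^2W_{xx}=G+\delta^2K_x,\qquad W(0)=W(X)=0 .$$
Then
$$
\nW:=\bigl(\|SW\|^2+\delta^2\||S|^{1/2}W_x\|^2\bigr)^{1/2}
\leq C\bigl(\|G\|+\delta\,\||S|^{1/2}K\|\bigr).
$$
\end{lemma}

\begin{proof}
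Let $g=|S|^{3/2}(iS)^{-1/2}$, with the principal square root. Then $|g|=|S|$ and
$|g_y|\leq C$. Let $\langle\cdot,\cdot\rangle$ be the inner product, linear in
its first argument, and write $\dot x=dx/dy$. Pair the equation with $W$,
multiply by $g$, and integrate by parts along $\Gamma$:
\begin{multline*}
\int_0^X\bigl(iSg\dot x\,|W|^2+\delta^2g\,\overline{\dot x}\,|W_x|^2\bigr)\,dy\\
=\int_0^X\bigl(g\dot x\,\langle G,W\rangle
-\delta^2g\,\overline{\dot x}\,\langle K,W_x\rangle
-\delta^2g_y\,\langle K+W_x,W\rangle\bigr)\,dy .
\end{multline*}
By \eqref{S}, the numbers $iSg\dot x$ and $g\overline{\dot x}$ both lie in the
sector $|\arg|\leq\frac\pi4+\frac\pi{12}=\frac\pi3$. So the real part of the
left side is at least $\frac12\nW^2$. Since $|S|\geq C^{-1}$, the
Cauchy--Schwarz inequality bounds the right side by
$$C\nW\bigl(\|G\|+\delta\||S|^{1/2}K\|+\delta\nW\bigr).$$
The last term is absorbed when $\delta$ is small.
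\end{proof}

In the new variables \eqref{system} becomes
\begin{equation}\label{scaled}
Z_x=\e^2S\sE Z+\sB U+f_1,\qquad iSU-\delta^2U_{xx}=i\sC Z+f_2,
\end{equation}
where
\begin{equation}\label{f}
|f_1|=O(\e^2)\,Q,\qquad |f_2|=O(\e)\,Q,\qquad Q=\e^2|Z|+\e|U|+|U_x| .
\end{equation}
The inviscid equation \eqref{inviscid} becomes
\begin{equation}\label{A}
Z_x=\sA Z,\qquad \sA=\sM/S+\e^2S\sE .
\end{equation}
We have $\sA\lesssim\rho^{-1}$ and $\sA_x\lesssim\rho^{-2}$. The next theorem
says that viscosity acts only through the Stokes layer on the inner wall.

\begin{theorem}\label{stokes}
Let $\delta\leq C^{-1}$. Let $Z_0$ solve \eqref{A} along $\Gamma$, with first
component $\Psi_0$, and suppose $Z_0\lesssim\rho$. Then \eqref{scaled} has
exactly one solution with $U(0)=U(X)=0$ and $Z(X)=Z_0(X)$, and
\begin{equation}\label{correction}
\bigl|\Psi(0)-\Psi_0(0)-\delta\,e^{i(\pi/4-\alpha/2)}\,\Psi_{0,x}(0)\bigr|
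\leq C\delta^{3/2}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{The inviscid propagator.} Let $\Phi(x,x')$ carry solutions of \eqref{A}
from $x'$ to $x$ along $\Gamma$. We claim that
\begin{equation}\label{Phi}
|\Phi(x,x')|\leq C\Lambda(x')\qquad\text{for }y\leq y'.
\end{equation}
Write $\sA=\sM_0S_x/S+\mathsf R$. Then $|\mathsf R|=O(\e+\e^{1/2}/\rho)$, so the
integral of $|\mathsf R|$ is $o(1)$ over the near part and $O(1)$ over $\Gamma$.
Without $\mathsf R$ the propagator is $(S(x)/S(x'))^{\sM_0}$. This matrix
satisfies \eqref{Phi} by \eqref{S}, since $\sM_0$ has the distinct eigenvalues
$s,1-s\in[0,1]$. Gronwall's inequality now gives the claim.

\emph{The boundary layers.} Let
$$
m=\delta^{-1}(iS(0))^{1/2}=\delta^{-1}e^{i(\alpha/2-\pi/4)},\qquad
m_X=\delta^{-1}(iS(X))^{1/2},
$$
and define
$$e_0=(1-x/X)\,e^{-mx},\qquad e_X=(x/X)\,e^{-m_X(X-x)} .$$
On $\Gamma$ we have $|\arg(mx)|\leq\frac\pi3$, so $|e^{-mx}|\leq e^{-y/2\delta}$.
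Also $|m_X|$ is of order $\e^{-1/2}$ and $\arg m_X\to\frac\pi4$. With
$\mathcal D=iS-\delta^2\partial_x^2$,
\begin{align*}
\mathcal De_0&=\bigl[i(S-S(0))(1-x/X)-2\delta^2m/X\bigr]e^{-mx},\\
\mathcal De_X&=\bigl[i(S-S(X))\,x/X-2\delta^2m_X/X\bigr]e^{-m_X(X-x)} .
\end{align*}
Since $|S_x|\leq1$, it follows that
\begin{equation}\label{layers}
\begin{gathered}
\|\Lambda e_0\|_1\leq C\delta,\qquad \|\Lambda e_0\|\leq C\delta^{1/2},\qquad
\|\mathcal De_0\|\leq C\delta^{3/2},\\
\|e_X\|_1+\|e_X\|+\|\mathcal De_X\|=o(1),\qquad
\|e_{0,x}\|+\|e_{X,x}\|=O(\e^{-1/4}).
\end{gathered}
\end{equation}

\emph{The decomposition.} Let $\chi\in\{0,1\}$, and let $(Z,U)$ be any solution
of \eqref{scaled} with $U(0)=U(X)=0$ and $Z(X)=\chi Z_0(X)$. Put
\begin{gather*}
Z_1=Z-\chi Z_0,\qquad U_0=\sC Z_0/S,\qquad U_1=\sC Z_1/S,\\
H=-\bigl(\chi U_0(0)+U_1(0)\bigr)e_0-\chi U_0(X)e_X,\qquad
W=U-\chi U_0-U_1-H .
\end{gather*}
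Then $Z_1(X)=0$ and $W(0)=W(X)=0$, and \eqref{scaled} says that
\begin{align}
Z_{1,x}&=\sA Z_1+\sB(H+W)+f_1,\label{Z1}\\
\mathcal DW&=\chi\delta^2U_{0,xx}-\mathcal DH+f_2+\delta^2U_{1,xx}.\label{W}
\end{align}
Let $\zeta=\sup_\Gamma|Z_1|$ and $\mathcal N=\chi+\zeta+\nW$. The hypothesis on
$Z_0$ and equation \eqref{A} give $\partial_x^lU_0\lesssim\rho^{-l}$ for
$l=0,1,2$. Equation \eqref{Z1} gives
\begin{equation}\label{U1}
U_1\lesssim\rho^{-1}\zeta,\qquad
U_{1,x}\lesssim\rho^{-2}\zeta+\rho^{-1}\bigl(|H|+|W|+|f_1|\bigr).
\end{equation}
These bounds and \eqref{layers} imply
$\|Q\|=O(\e^{-1/4})\mathcal N+O(1)\|f_1\|$. By \eqref{f} the last term can be
absorbed. Since $X=O(\e^{-1})$, we conclude that
\begin{equation}\label{small}
\|f_1\|_1+\|f_1\|+\|f_2\|=o(1)\,\mathcal N .
\end{equation}

\emph{The estimates.} From \eqref{U1}, \eqref{Lambda}, \eqref{layers} and
\eqref{small},
$$
\||S|^{1/2}U_{1,x}\|\leq C\bigl(\delta^{1/2}\chi+\zeta+\nW\bigr)+o(1)\mathcal N.
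$$
Apply Lemma \ref{transform} to \eqref{W}, with $K=U_{1,x}$. This gives
$$
\nW\leq C\bigl(\delta^{3/2}\chi+\delta\zeta+\delta\nW\bigr)+o(1)\mathcal N .
$$
Next, \eqref{Z1} gives
\begin{equation}\label{duhamel}
Z_1(x)=-\int_x^X\Phi(x,x')\bigl(\sB(H+W)+f_1\bigr)\,dx' .
\end{equation}
Here $\|\Lambda W\|_1\leq\|\Lambda/S\|\,\|SW\|\leq C\nW$. So by \eqref{Phi},
$$\zeta\leq C\bigl(\delta\chi+\delta\zeta+\nW\bigr)+o(1)\mathcal N .$$
For $\delta\leq C^{-1}$ and small $\e$, these two inequalities imply
\begin{equation}\label{apriori}
\zeta\leq C\delta\chi,\qquad \nW\leq C\delta^{3/2}\chi .
\end{equation}

With $\chi=0$ we get $Z=0$ and $U=0$. Thus the map from the six-dimensional
solution space to $(U(0),U(X),Z(X))\in\C^6$ is injective, hence bijective. This
proves existence and uniqueness.

Finally take $\chi=1$ and $x=0$ in \eqref{duhamel}. By \eqref{layers},
\eqref{small} and \eqref{apriori}, everything except the term $-U_0(0)e_0$ of
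$H$ contributes at most $C\delta^{3/2}$. Also
$\Phi(0,x)\sB(x)-\sB(0)\lesssim y$ and $\int_\Gamma e_0\,dx=1/m+o(1)$. Therefore
$$|Z_1(0)-\sB(0)U_0(0)/m|\leq C\delta^{3/2}.$$
The first component of $\sB U_0=\sM Z_0/S$ is $\Psi_{0,x}$, because the first
row of $\sE$ is zero. This proves \eqref{correction}.
\end{proof}

\section{The inviscid solution near the inner wall}\label{wall}

We keep the conventions of Section \ref{green}. The wavenumber will now depend
on a real parameter $a\in[-2,2]$.

\begin{lemma}\label{outer}
There is a number $\beta>0$ depending only on the flow and $k_0$, with $\beta=1$
if $\Omega_1>0$, such that the following holds. For small $\e$ there are real
wavenumbers $k(a)=k_0+O(\e^{1/2})$ and nonzero solutions $Z_0$ of \eqref{A} on
$\Gamma$, continuous in $(a,\alpha)$, with $Z_0\lesssim\rho$, $\Psi_0(X)=0$ and
\begin{equation}\label{atwall}
|\Psi_0(0)-\beta(a-e^{i\alpha})|+|\Psi_{0,x}(0)-1|\leq Cs+o(1).
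\end{equation}
\end{lemma}

\begin{proof}[Proof when $\Omega_1>0$]
Now $0<s\leq\frac14$. For $(\omega,k)$ near $(0,k_0)$, the exponents at
$\sigma=0$ are analytic functions $s_-$ and $s_+=1-s_-$, with $s_-(0,k_0)=s$.
They do not differ by an integer. So \eqref{inviscid} has a basis of solutions
$$Y^\pm=(\psi^\pm,p^\pm)^T=\sigma^{s_\pm}P_\pm(\sigma,\omega,k).$$
The vectors $P_\pm$ are analytic in a neighborhood of
$[0,\tau(R)]\times\{(0,k_0)\}$ and real for real arguments, and their first
components equal $1$ at $\sigma=0$. On $\Gamma$ we take $-\pi\leq\arg\sigma\leq0$.

The function $b(\omega,k)=-\psi^+(R)/\psi^-(R)$ is analytic near $(0,k_0)$.
Indeed $\psi^+(R)=0$ at that point, so $\psi^-(R)\neq0$ there. By Lemma
\ref{neutral}(b), the real number $b_k=\partial_kb(0,k_0)$ is not zero. Choose
$$k=k_0+a\,\e^{1-2s}/b_k,\qquad Z_0=\e^{s-1}(Y^++bY^-).$$
Then $\Psi_0(X)=0$. Since $\omega=o(\e^{1-2s})$, we have
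$b=\e^{1-2s}(a+o(1))$. Since $s_--s=O(\e^{1/2})$, we have $\e^{s_--s}\to1$.
Hence
$$Z_0=(1+o(1))\,S^{s_+}P_++(a+o(1))\,S^{s_-}P_- ,$$
where the two terms $o(1)$ do not depend on $x$.

On the near part, $P_\pm$ tend to the orthonormal eigenvectors of $\sM_0$. So
$Z_0\lesssim\rho$. At $x=0$ we have $S=e^{i(\alpha-\pi)}$ and $S_x=1$, and
$$
\Psi_0=S^{1-s}+aS^s+o(1),\qquad \Psi_{0,x}=(1-s)S^{-s}+as\,S^{s-1}+o(1).
$$
This gives \eqref{atwall} with $\beta=1$.
\end{proof}

\begin{proof}[Proof when $\Omega_1=0$]
Now $s=0$, $n=1$, $A=\frac12$ and $\Omega=\tau$. We work in the variable $r$, on
the image of $\Gamma$. There $|\tau|=O(|\sigma|)$, so \eqref{scalar} gives
\begin{equation}\label{q}
q_\omega=O\Bigl(\frac1{|\sigma|}\Bigr),\qquad
q_\omega-q_0=O\Bigl(\frac{\e}{|\tau\sigma|}\Bigr).
\end{equation}
Let $k=k_0+O(\e)$, and write $\psi^+$ for the solution with $\omega=0$ and this
$k$. It is analytic at $r=1$, with $\psi^+(1)=0$ and $(\psi^+)'(1)=1$, and
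$\psi^+(R)=O(\e)$. Let $\psi_0$ solve \eqref{scalar} with $\psi_0(R)=0$ and
$\psi_0'(R)=(\psi^+)'(R)$.

The difference $d=\psi_0-\psi^+$ satisfies $d(R)=O(\e)$, $d'(R)=0$ and
$$(rd'/N)'=O\bigl((|d|+\e)/|\sigma|\bigr).$$
Integrate twice from $R$. If $r'$ lies beyond $r$ on the path, then
$|r'-r|=O(|\sigma(r')|)$. So Gronwall's inequality gives $d=O(\e)$, and then
$d'=O(\e\log\frac1\e)$. Thus $\psi_0$ and $p_0=(r\sigma\psi_0'-\psi_0)/N$ are
$O(|\sigma|)$. The solution $Z_0=(\psi_0,p_0)^T/\e$ therefore satisfies
$Z_0\lesssim\rho$ and $\Psi_{0,x}(0)=1+o(1)$.

Green's identity for $\psi_0$ and $\psi^+$ reads
$$
\frac{\psi_0(1)}{N(1)}=-\frac{R}{N(R)}\,(\psi^+)'(R)\,\psi^+(R)
-\int_1^R(q_\omega-q_0)\,\psi_0\psi^+\,dr .
$$
By \eqref{q} the integrand is $O(\e)$. Dominated convergence shows that the
integral equals $\omega I+o(\e)$, where, with $k=k_0$,
$$
I=\int_1^R\frac{2k^2r}{N}\Bigl(2+\frac1N\Bigr)\frac{(\psi^+)^2}{\tau^2}\,dr>0 .
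$$
The boundary term equals $\gamma(k-k_0)+o(\e)$ with $\gamma$ real. We have
$\gamma\neq0$ by Lemma \ref{neutral}(b), and because the zero of
$\psi^+(\cdot,k_0)$ at $R$ is simple. Choose $k=k_0+a\e I/\gamma$. Then
\eqref{atwall} holds with $\beta=(1+k_0^2)I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Apply Theorem \ref{stokes} to the solution $Z_0$ of Lemma \ref{outer}, and put
$E(a,\alpha)=\Psi(0)$. By uniqueness, $E$ is continuous. By \eqref{correction}
and \eqref{atwall},
\begin{equation}\label{E}
\bigl|E-\beta(a-e^{i\alpha})-\delta e^{i(\pi/4-\alpha/2)}\bigr|
\leq C(\delta^{3/2}+s)+o(1).
\end{equation}

Fix $\delta\leq\beta/4$ so small that Theorem \ref{stokes} applies and
$C\delta^{1/2}\leq\frac1{32}$. If $\Omega_1>0$, then $\delta$ is an absolute
constant. Since $s\leq\frac43J(k_0)$, we can then choose an absolute constant
$J_*$ so that $Cs\leq\delta/32$. If $\Omega_1=0$, then $s=0$ and nothing more is
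needed. In both cases the right side of \eqref{E} is at most $\delta/8$ for all
small $\e$.

Let $\alpha_0=\delta/(4\beta)\leq\frac1{16}$, and consider the rectangle
$|a|\leq2$, $\alpha_0\leq\alpha\leq\frac\pi2$. On its four sides, \eqref{E} gives
\begin{align*}
\Re E&\geq\beta-\delta/8>0 &&\text{for }a=2,\\
\Re E&\leq-2\beta+9\delta/8<0 &&\text{for }a=-2,\\
\Im E&\leq-\beta+\delta/8<0 &&\text{for }\alpha=\pi/2,\\
\Im E&\geq-\delta/4+\delta/2-\delta/8>0 &&\text{for }\alpha=\alpha_0 .
\end{align*}
By the Poincar\'e--Miranda theorem, $E$ vanishes at some point of the rectangle.

At that point we have a solution of \eqref{system}, with $k$ real, for which
$\psi$ and $U$ vanish at $r=1$ and $r=R$. It is holomorphic in $\Re r>0$, so it
solves \eqref{eigen} on the real interval. Its pressure is nonzero at $R$, since
$Z(X)=Z_0(X)\neq0$. So the third equation of \eqref{eigen} shows that $w$ does
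not vanish identically. Finally, $\e=(\nu/\delta^2)^{1/3}$ takes all small
values as $\nu$ does, and
$$\Re\lambda=\Im\omega\geq\delta^{-2/3}\sin\alpha_0\cdot\nu^{1/3}.\qedhere$$
\end{proof}

\begin{remark}
The source of the growth can be read off from \eqref{E}. The term
$\delta e^{i\pi/4}$ comes from the Stokes layer on the inner cylinder, and it
moves the zero of $E$ into $\alpha>0$. The error $Cs$ contains the absorption of
the wave at the radius where it corotates with the fluid. This is why $J$ has to
be small. The layer on the outer cylinder contributes only $o(1)$.
\end{remark}

\section{Conclusions}

Integration along a rotated contour has allowed us to prove that Rayleigh's
condition does not imply linear stability for viscous flow between rotating
cylinders. With the inner cylinder at rest, the flow is unstable at all large
Reynolds numbers for every radius ratio. For wide gaps the instability reaches
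into the quasi-Keplerian regime, up to any ratio $\Omega_1/\Omega_2<3$.

We have not computed $J_*$, $R_0$ or $\nu_0$. The Reynolds numbers involved may
be far above those of present experiments, and the theorem does not conflict
with observations such as \cite{JBSG}. It also says nothing about
$\Omega_1\geq3\Omega_2$, or about quasi-Keplerian flows in narrow gaps. In
particular, we do not know whether the flows with the exact Keplerian ratio
$\Omega_1/\Omega_2=R^{3/2}$ are linearly stable.

Natural next steps are to find the best constant in Theorem \ref{criterion}, and
to describe all Rayleigh-stable Couette flows that become unstable as $\nu\to0$.

\end{document}
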